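# Self-similar wild Cantor Julia sets in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ and every $s\in(n-2,n)$ we construct a hyperbolic uniformly quasiregular map of $\mathbb R^n$, of polynomial type, whose Julia set is a self-similar wild Cantor set of Hausdorff dimension $s$. We also prove that no other Hausdorff dimension occurs for a wild Cantor Julia set of a hyperbolic uniformly quasiregular map.

## 1. Introduction

A quasiregular self-map of $\mathbb R^n$ or $S^n$ is *uniformly quasiregular* (uqr) if its iterates have uniformly bounded dilatation. A map of $\mathbb R^n$ has *polynomial type* if $f(x)\to\infty$ as $x\to\infty$. A non-injective uqr map is *hyperbolic* if its Julia set $J(f)$ misses the post-branch set, which is the closure of the forward orbit of the branch set.

A Cantor set is *tame* if an ambient homeomorphism carries it into a line, and *wild* otherwise. We call it *self-similar* if it is the disjoint union of its images under finitely many contracting similarities.

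### Previous results

* Fletcher and Wu [FW] constructed uqr maps of $\mathbb R^3$ whose Julia sets are Antoine necklaces. Examples of higher genus, also in dimension three, are due to Fletcher and Stoertz [FS] and to Fletcher, Stoertz and Vellis [FSV].
* Pankka and Wu [PW] constructed uqr maps in dimension four with wild Cantor Julia sets. Their sets are quasi-self-similar.
* For $n\ge5$, the first uqr maps of polynomial type with Cantor Julia sets were found by Nicks [Ni] in 2026. Those Cantor sets are tame.

To my knowledge, no wild Cantor Julia set was known for $n\ge5$. Even the existence of a self-similar wild Cantor set in $\mathbb R^n$, $n\ge4$, is a question of Garity, Repovš and Željko [GRZ, p. 298]. Frolkina [Fr, Remark 3.5] records it as apparently open, and notes that Rushing [Ru, p. 611] indicated the possibility without a detailed proof.

### New results

**Theorem A.** *Let $n\ge3$ and $n-2<s<n$. There are hyperbolic uqr maps $f:\mathbb R^n\to\mathbb R^n$ of polynomial type, of arbitrarily large degree, with the following properties.*

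1. *$J(f)$ is a wild Cantor set. In fact $\mathbb R^n\setminus J(f)$ is not simply connected.*
2. *$J(f)$ is self-similar: $J(f)=\bigsqcup_j\varphi_j(J(f))$ for contracting similarities $\varphi_j$, and $f=\varphi_j^{-1}$ near $\varphi_j(J(f))$.*
3. *$\dim_H J(f)=s$.*
4. *$J(f)$ is the closure of the repelling periodic points.*

**Theorem B.** *Let $n\ge3$. If the Julia set of a hyperbolic uqr map of $S^n$ is a wild Cantor set, then its Hausdorff dimension lies in $(n-2,n)$. The same holds for every self-similar wild Cantor set in $\mathbb R^n$.*

Thus the question of [GRZ] has a positive answer in every dimension, and the range in Theorem A is exact. By comparison, general wild Cantor sets attain both endpoints $n-2$ and $n$ [Ru].

### Method and credit

We link $(n-2)$-tori one circle factor at a time, following Blankinship [Bl], and arrange that all the tori are translates of a single torus. Nash's spirals [Na] give an almost flat copy of the core inside a thickened torus. Along this copy we place the whole link by exact similarities.

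The branched cover is built from windings and involution quotients, as in [FW]. An Eckmann–Hilton type interchange argument makes each of these a global map of $\mathbb R^n$, so no extension theorem of Berstein–Edmonds type is needed. Finally, we graft the result into Mayer's power map [May]. The extra sheets are made conformal, in the spirit of [IM] and [Ni].

For basic facts on quasiregular maps and their iteration see [Ri] and [Be].

## 2. Conventions

Put $k=n-2$, $\mathbb T=\mathbb R/\mathbb Z$, and
$$Y=\mathbb T\times\mathbb R^2,\qquad M_i=\mathbb R^i\times\mathbb T^{k-i}\times\mathbb R^2,\qquad M=M_0 .$$
Thus $M_k=\mathbb R^n$. Coordinates are $(x,z)$ on $Y$ and $\mathbb R^3$, and $(x_1,\dots,x_k,z)$ on $M_i$, where $z=(u,v)$. Let $p:\mathbb R^n\to M$ be the covering projection, and set
$$D=\mathbb T^k\times\{|z|\le1\},\qquad \Sigma=\mathbb T^k\times\{0\}.$$
Juxtaposition of maps denotes composition.

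In Sections 2–8, embeddings are smooth, and they preserve orientation when they have codimension zero. We write $\alpha\simeq\alpha'$ for smooth isotopy through embeddings.

A *tube* is an embedding of $Y$ in $\mathbb R^3$ or in $Y$. Its *core* is the image of $\mathbb T\times\{0\}$. A tube in $\mathbb R^3$ is *untwisted* if it gives its core the zero framing. A tube in $Y$ is untwisted if it lifts to an untwisted tube in $\mathbb R^3$.

We use three standard facts [Hi, Chapters 4 and 8].

**(I) Isotopy extension.** If $\alpha\simeq\alpha'$ and $Z$ is a compact subset of their domain, then $h\alpha=\alpha'$ on $Z$, where $h$ is the end of a compactly supported diffeotopy of the target.

**(II) Disc theorem.** In a connected oriented $n$-manifold, any two embeddings of a finite disjoint union of closed $n$-balls differ by a compactly supported diffeomorphism. Also, every embedding $\mathbb R^3\to\mathbb R^3$ is isotopic to the identity.

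**(III) Uniqueness of tubular neighbourhoods.** Two finite families of disjoint untwisted tubes are isotopic if their cores are isotopic as ordered oriented links.

Let $\gamma$ be a map whose domain and target are each $Y$ or $\mathbb R^3$. We write $\gamma^{(i)}$ for the map that acts as $\gamma$ on $(x_i,z)$ and leaves the other coordinates $x_j$ unchanged, whether they lie in $\mathbb R$ or in $\mathbb T$. An isotopy of $\gamma$ gives an isotopy of $\gamma^{(i)}$.

The standard untwisted tube is
$$\sigma(x,u,v)=(e^u\sin2\pi x,\ e^u\cos2\pi x,\ v).$$
It acts only on the variables $(x,u)$.

**Lemma 2.1.** *For $i\ne j$ we have $\sigma^{(i)}\sigma^{(j)}\simeq\sigma^{(j)}\sigma^{(i)}$.*

*Proof.* Conjugating by rotations of the $z$-plane gives an isotopy from $\sigma$ to a tube $\sigma'$ that acts only on $(x,v)$. The maps $\sigma^{(i)}$ and $\sigma'^{(j)}$ act on disjoint sets of variables, so they commute. ∎

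## 3. A chain whose links are translates

*Angle doubling* is the map $\zeta\mapsto\zeta^2/|\zeta|$ in one complex coordinate, with $0\mapsto0$ and the other coordinates fixed. Let $U$ and $V$ be the angle doublings of $\mathbb R^3$ in $u+ix$ and in $x+iv$, respectively. With $\theta(x,z)=(2x,z)$ we have
$$U^{-1}(\sigma(y))=\sigma(\theta^{-1}(y)),\qquad y\in Y. \tag{3.1}$$

### The quotient by an involution

Let $\iota(x,u,v)=(-x,u,-v)$, on $\mathbb R^3$ or on $Y$. The fibres of $V$ are the $\iota$-orbits. Put
$$\omega(x,v)=\frac{(\sin2\pi x,\cos2\pi x,v)}{\sqrt{1+v^2}},\qquad \hat\sigma(x,u,v)=e^u\omega(x,v).$$
The tubes $\hat\sigma$ and $\sigma$ agree to first order along the core, so $\hat\sigma\simeq\sigma$.

The image of $\omega$ is $S^2$ minus the two poles, and the poles form the fibre of $V$ over $*=(-1,0,0)$. Choose a diffeomorphism $\omega':\mathbb R^2\to S^2\setminus\{*\}$ such that $\kappa(x,u,v)=e^u\omega'(x,v)$ preserves orientation. By (II), $\kappa\simeq\mathrm{id}$. Define
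$$q=\kappa^{-1}V\hat\sigma:Y\to\mathbb R^3 .$$
The map $q$ is proper and acts only on $(x,v)$. Its fibres are the $\iota$-orbits. Off the fixed lines of $\iota$ it is an orientation-preserving local diffeomorphism. Moreover,
$$V^{-1}(\kappa(y))=\hat\sigma(q^{-1}(y)),\qquad y\in\mathbb R^3. \tag{3.2}$$

### The Bing double

Consider in $Y$ the discs
$$\Delta_0=\{v=u,\ 9(x-\tfrac14)^2+u^2\le1\},\qquad \Delta_1=\iota\Delta_0\subset\{v=-u\}.$$
They meet the axis $\mathbb T\times\{0\}$ in the arcs $[-\frac1{12},\frac7{12}]$ and $[\frac5{12},\frac{13}{12}]$. Their boundaries $C_0$ and $C_1$ are therefore disjoint. Orient $C_0$, and orient $C_1$ as $\iota C_0$. Let $\gamma$ be an untwisted tube with core $C_0$, so thin that it is disjoint from $\iota\gamma$. Then $q\gamma$ is a tube in $\mathbb R^3$.

**Lemma 3.1.** $q\gamma\simeq\sigma$.

*Proof.* Since $q$ preserves $u$, the height function $u$ has exactly two critical points on $qC_0$. Hence $qC_0$ is unknotted.

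Let $C'$ be a slightly larger concentric ellipse in the annulus $\{v=u\}$. It represents the framing of $\gamma$. Computing with the singular disc $q|\Delta_0$ gives
$$\operatorname{lk}(qC_0,qC')=\Delta_0\cdot C'+\Delta_0\cdot\iota C'.$$
The curve $C'$ misses $\Delta_0$. The curve $\iota C'$ crosses the separating annulus $\{v=u\}$ exactly twice, hence with opposite signs. Both crossings lie in $\Delta_0$, off the fixed lines of $\iota$. So the linking number is zero, and (III) applies. ∎

Let $\tau(x,z)=(x+\frac14,z)$.

**Lemma 3.2.** *There is a tube $\rho_0$ in $Y$ such that:*

* *$\rho_0$ and $\rho_1=\tau\rho_0$ have disjoint images contained in $\{|z|<1\}$;*
* *the pair $(\rho_0,\rho_1)$ is isotopic to $(\gamma,\iota\gamma)$;*
* *$\rho_0$ lifts to a tube $b:Y\to\mathbb R^3$ with $b\simeq\sigma$.*

*Proof.* For this proof only, move both discs by $(x,z)\mapsto(x,\varepsilon z+e^{2\pi ix})$, which is isotopic to the identity. For small $\varepsilon$ they then lie in $\Omega=\{|z-e^{2\pi ix}|<\frac12\}$. The four sets $\tau^j\Omega$, $j\bmod4$, are disjoint. Hence
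$$Z=(\Delta_0\cup C_1)\ \cup\ \tau^{-1}(C_0\cup\Delta_1)\ \cup\ \tau^{-2}\Delta_1\ \cup\ \tau\Delta_0$$
is a union of four disjoint discs and two circles. It does not separate $Y$.

Join $C_0$ to $\tau^{-1}C_1$ by an arc whose interior misses $Z$. By general position, we may assume that the arc misses its $\tau$-translate. Thicken it to a narrow band $R$ that meets $Z$ only in its two ends and satisfies $R\cap\tau R=\emptyset$. After adding a half twist to $R$ if necessary, the disc $\Delta_0\cup R\cup\tau^{-1}\Delta_1$ has a boundary $C$ oriented consistently with both $C_0$ and $\tau^{-1}C_1$. Smooth the corners.

The curve $C$ is obtained from $C_0$ by pushing an arc across the disc $R\cup\tau^{-1}\Delta_1$. The curve $\tau C$ is obtained from $C_1$ by pushing an arc across the disc $\tau R\cup\tau\Delta_0$. By the choice of $Z$, these two discs are disjoint, and they meet $C_0\cup C_1$ only in the arcs being pushed. Thus $(C,\tau C)$ is isotopic to $(C_0,C_1)$.

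Take a thin untwisted tube about $C$, and shrink the $z$-coordinate of $Y$ so that it lies in $\{|z|<1\}$. Shrinking commutes with $\tau$. Call the resulting tube $\rho_0$. Its core bounds a disc, so it has an unknotted lift. The assertions now follow from (III). ∎

## 4. The periodic link and its branched covers

Define
$$\beta=b^{(1)}\cdots b^{(k)}:M\to\mathbb R^n,\qquad K=\beta(D),\qquad \Lambda=(\mathbb Z+\{0,\tfrac14\})^k\times\{0\}.$$
For $a\in\{0,1\}^k$ put $\rho_a=\rho_{a_1}^{(1)}\cdots\rho_{a_k}^{(k)}:M\to M$. These are embeddings with disjoint images. Only the $i$th factor involves $x_i$, so
$$\rho_a(y)=p\big(\beta(y)+(a/4,0)\big). \tag{4.1}$$
It follows that **the translates $K+t$, $t\in\Lambda$, are pairwise disjoint.**

Let $\mathcal W$ be the semigroup of self-maps of $\mathbb R^n$ generated by the $U^{(i)}$, the $V^{(i)}$, and the compactly supported diffeomorphisms. Its elements are locally Lipschitz and quasiregular.

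Put $e_i=\sigma^{(k)}\cdots\sigma^{(i+1)}:M_i\to\mathbb R^n$, with $e_k=\mathrm{id}$. Call an embedding $M_i\to\mathbb R^n$ *standard* if it is isotopic to $e_i$. By Lemma 2.1 the order of the factors is immaterial. In particular $\beta$ is standard.

**Definition.** A proper map $\pi:M_i\to M_j$ is *realizable* if, for all standard embeddings $\alpha$ of $M_i$ and $\alpha'$ of $M_j$ and every compact $Z\subset M_j$, there is $F\in\mathcal W$ with
$$F^{-1}(\alpha'(y))=\alpha(\pi^{-1}(y))\qquad\text{for all }y\in Z .$$

By (I), it suffices to check this for one pair $(\alpha,\alpha')$. Compositions of realizable maps are realizable. A compactly supported diffeomorphism of $M_i$ is realizable: conjugate it by $e_i$ and extend by the identity.

**Lemma 4.1.** *The maps $q^{(i)}:M_{i-1}\to M_i$ are realizable. If $N$ is a power of $2$, so is the covering $E_N:M\to M$ given by $E_N(x,z)=(Nx,Nz)$.*

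*Proof.* For $q^{(i)}$, take $\alpha=e_i\hat\sigma^{(i)}$, $\alpha'=e_i\kappa^{(i)}$ and $F=V^{(i)}$. Both embeddings are standard. The map $V^{(i)}$ acts on $(x_i,v)$, whereas $e_i$ acts on $(x_{i+1},\dots,x_k,u)$. So (3.2) gives the required identity.

For $\theta^{(i)}$, take $\alpha=\alpha'=\sigma^{(i)}\prod_{j\ne i}\sigma^{(j)}$ and $F=U^{(i)}$. The factors with $j\neq i$ do not involve $x_i$, so (3.1) gives the identity.

The dilation $\pi(x,z)=(x,2z)$ is isotopic to the identity. For it, take $\alpha=e_0\pi$, $\alpha'=e_0$ and $F=\mathrm{id}$.

Finally, $E_N$ is a composition of maps of the last two kinds. ∎

**Proposition 4.2.** *There is a realizable map $Q:M\to\mathbb R^n$ such that*
$$Q^{-1}(y)=p(y+\Lambda)\qquad\text{for all }y\in K .$$

*Proof.* Write $s_i=\sigma^{(1)}\cdots\sigma^{(i)}$, with $s_0=\mathrm{id}$. The maps $q^{(i)}$ and $s_{i-1}$ act on disjoint sets of variables. Hence, for $y\in M$,
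$$(q^{(i)})^{-1}\big(s_{i-1}(q\gamma)^{(i)}(y)\big)=\big\{s_{i-1}\gamma^{(i)}(y),\ s_{i-1}(\iota\gamma)^{(i)}(y)\big\}.$$
By Lemma 3.1, $s_{i-1}(q\gamma)^{(i)}\simeq s_i$. By Lemma 3.2, the pair of embeddings on the right is isotopic to $(s_{i-1}\rho_0^{(i)},s_{i-1}\rho_1^{(i)})$.

Using (I), compose $q^{(i)}$ on both sides with compactly supported diffeomorphisms. We obtain a realizable map $Q_i:M_{i-1}\to M_i$ with
$$Q_i^{-1}(s_i(y))=\{s_{i-1}\rho_0^{(i)}(y),\ s_{i-1}\rho_1^{(i)}(y)\},\qquad y\in D .$$
Both $\rho_0^{(i)}$ and $\rho_1^{(i)}$ map $D$ into $D$. Therefore
$$(Q_k\cdots Q_1)^{-1}(s_k(y))=\{\rho_a(y):a\in\{0,1\}^k\},\qquad y\in D.$$
Choose a compactly supported diffeomorphism $h$ with $hs_k=\beta$ on $D$. By (4.1), $Q=hQ_k\cdots Q_1$ has the required property. ∎

## 5. Placing the link by similarities

Call a diffeomorphism of $M$ *admissible* if it is the end of a diffeotopy with compact support in $\operatorname{int}D$. The next lemma is one stage of Nash's construction [Na].

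**Lemma 5.1.** *There is $c>0$ with the following property. For every $\varepsilon>0$ there is an admissible $h_0$ such that, at every point of $\Sigma$, the derivative of $c^{-1}\beta h_0$ is within $\varepsilon$ of $SO(n)$.*

*Proof.* Let $g=\sum g_{ij}\,dx_i\,dx_j$ be the metric on $\Sigma$ induced by $\beta$. Choose $A>\max|g_{ij}|$, and then choose $c$ with $c^2>2kA$. We have
$$c^2\sum_i dx_i^2-g=\sum_i\big(c^2-g_{ii}-2(k-1)A\big)dx_i^2+\sum_{i<j}\sum_{\pm}\big(A\mp\tfrac12g_{ij}\big)(dx_i\pm dx_j)^2 .$$
This is a finite sum of terms $a^2\,d\ell^2$, where $a$ is a smooth positive function and $\ell$ is a linear form with integer coefficients.

Let $w:\Sigma\to\operatorname{int}K$ be an embedding with an orthonormal normal frame $\nu_1,\nu_2$. For large $\lambda\in2\pi\mathbb N$ put
$$\tilde w=w+\frac a\lambda\big(\cos(\lambda\ell)\,\nu_1+\sin(\lambda\ell)\,\nu_2\big).$$
Then
$$d\tilde w=dw+a\big(-\sin(\lambda\ell)\,\nu_1+\cos(\lambda\ell)\,\nu_2\big)d\ell+O(1/\lambda).$$
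So the induced metric increases by $a^2d\ell^2+O(1/\lambda)$. Since $\tilde w$ is a small section of the normal bundle of $w$, it is an embedding isotopic to $w$ in $\operatorname{int}K$. In particular its normal bundle is again trivial.

Start with $\beta|\Sigma$ and apply this step to each term in turn. By (I) we obtain an admissible $h_1$ such that $\alpha_1=\beta h_1$ induces on $\Sigma$ a metric as close as we wish to $c^2\sum dx_i^2$.

It remains to correct the normal derivatives. Project $\partial_u\alpha_1,\partial_v\alpha_1$ to the normal space and apply Gram–Schmidt, obtaining $\nu_1,\nu_2$. Define $L(x):\mathbb R^2\to\mathbb R^k\times\mathbb R^2$ by
$$d\alpha_1(x,0)\,L(x)(u,v)=c(u\nu_1+v\nu_2).$$
Its $\mathbb R^2$-block is triangular with positive diagonal. Hence
$$(x,z)\mapsto(x,0)+(1-t)(0,z)+tL(x)z,\qquad 0\le t\le1,$$
is an isotopy of a small neighbourhood of $\Sigma$ in $\operatorname{int}D$. By (I), its end agrees near $\Sigma$ with an admissible $h_2$.

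Along $\Sigma$, the derivative of $\beta h_1h_2$ has positive determinant and Gram matrix arbitrarily close to $c^2I$. Take $h_0=h_1h_2$. ∎

Put $p_N(y)=p(y/N)$, so that $E_Np_N=p$.

**Proposition 5.2.** *For every sufficiently large integer $N$ there is an admissible $h$ such that, for each $t\in\Lambda$, the map*
$$\varphi_t(y)=\beta h p_N(y+t),\qquad y\in K,$$
*is the restriction of an orientation-preserving similarity of ratio $c/N$.*

*Proof.* By compactness and periodicity, there is $\delta>0$ such that the $\delta$-neighbourhoods of the sets $K+t$, $t\in\Lambda$, are disjoint. Let $B(0,R_0)$ contain the $\delta$-neighbourhood of $K$. Choose a smooth $\eta:\mathbb R^n\to[0,1]$ supported in that neighbourhood and equal to $1$ on the $\delta/2$-neighbourhood of $K$. Fix $\varepsilon>0$ with
$$2\varepsilon R_0<\delta/2,\qquad 2\varepsilon(1+R_0\|\nabla\eta\|_\infty)<\tfrac12 .$$
Let $\alpha=\beta h_0$ be given by Lemma 5.1.

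For $t\in\Lambda$, choose $O_t\in SO(n)$ within $\varepsilon$ of $c^{-1}d\alpha(p_Nt)$, depending only on $p_Nt$. Put
$$S_t(y)=\alpha p_N(t)+\frac cN\,O_t(y-t),\qquad \Phi_t=S_t^{-1}\alpha p_N .$$
Then $\Phi_t(t)=t$. For large $N$, uniform continuity of $d\alpha$ on $D$ gives $\|d\Phi_t-I\|\le2\varepsilon$ on $B(t,R_0)$, for all $t$. Define
$$\Psi(y)=y+\sum_{t\in\Lambda}\eta(y-t)\big(\Phi_t(y)-y\big).$$
The summands have disjoint supports, so $|\Psi-\mathrm{id}|<\delta/2$ and $\|d\Psi-I\|<\frac12$. Thus $\Psi$ is a diffeomorphism, linearly isotopic to the identity. It commutes with translations by $N\mathbb Z^k$, so it descends through $p_N$ to a diffeomorphism $\psi$ of $M$. This $\psi$ is admissible once $N>R_0$.

Let $h=h_0\psi^{-1}$. If $y\in K+t$, then $y'=\Psi^{-1}(y)$ is within $\delta/2$ of $K+t$. Hence $\Phi_t(y')=\Psi(y')=y$, and
$$\beta hp_N(y)=\alpha p_N(y')=S_t(y).\qquad∎$$

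The map $\varphi_t$ depends only on $t$ modulo $N\mathbb Z^k$. We therefore have $(2N)^k$ similarities, and their images $\varphi_t(K)$ are disjoint subsets of $\operatorname{int}K$.

## 6. Grafting into a power map

We recall Mayer's construction [May], with one normalization. Let $W$ denote angle doubling in $y_1+iy_2$, on $\mathbb R^{n-1}$ or on $\mathbb R^n$. Let $y_*=(0,0,\frac12,\dots,\frac12)\in\mathbb R^{n-1}$. Let $\chi:\mathbb R^{n-1}\to S^{n-1}$ be the inverse stereographic projection centred at $y_*$ that takes $\{|y-y_*|=\frac12\}$ to a great sphere.

Choose a piecewise smooth bi-Lipschitz homeomorphism $A$ from $[0,1]^{n-1}$ onto the hemisphere $\overline{\chi(\{y_2\ge0\})}$, with
$$A=\chi W\quad\text{near }y_* . \tag{6.1}$$
To obtain one, first map the cube radially from $y_*$ onto the quarter-ball of radius $\frac12$, fixing a neighbourhood of $y_*$. Next apply $\chi W$, which gives a spherical lune of angle $\pi/2$. Finally open this lune to the hemisphere, fixing a neighbourhood of $\chi(y_*)$.

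Extend $A$ to $\mathbb R^{n-1}$ by reflecting in the faces of the cubes and in the boundary of the hemisphere. Then (6.1) holds in a full neighbourhood of $y_*$. The fibres of $A$ are the orbits of the group $\Gamma$ of even products of reflections in the hyperplanes $\{y_i=l\}$, $l\in\mathbb Z$.

For an integer $d\ge1$ we have $d\Gamma d^{-1}\subset\Gamma$. So $L_d(A(y))=A(dy)$ defines a sense-preserving Lipschitz map of $S^{n-1}$ of degree $d^{n-1}$. Almost everywhere, the singular values of its derivative lie in $[d/C,Cd]$, with $C$ independent of $d$. Put
$$P_d(r\zeta)=\max(r,r^d)\,L_d(\zeta),\qquad r\ge0,\ \zeta\in S^{n-1}.$$
Then $P_1=\mathrm{id}$ and $P_dP_{d'}=P_{dd'}$. On $\{|x|>1\}$ this is Mayer's power map, and its dilatation there is bounded independently of $d$.

Let $\mathcal P$ be the class of locally Lipschitz maps $g:\mathbb R^n\to\mathbb R^n$ such that:

* $g$ is a smooth local diffeomorphism off a closed null set;
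* the Jacobian of $g$ is locally essentially bounded below by positive constants;
* $g=P_d$ outside a compact set, for some $d$.

These maps are proper and quasiregular. The class $\mathcal P$ is closed under composition. It contains every $P_d$ and every compactly supported diffeomorphism.

**Lemma 6.1.** *Let $w$ be a composition of maps $U^{(i)}$ and $V^{(i)}$. There are maps $g\in\mathcal P$ of arbitrarily large degree with $g=w$ near $0$.*

*Proof.* For large $d$, the set $d^{-1}(y_*+2\mathbb Z^{n-1})$ contains a point $y$ near which $A$ is a smooth local diffeomorphism. By (6.1), near $\frac12A(y)$ we have $P_d=\chi_1W\chi_2$, where $\chi_1,\chi_2$ are local diffeomorphisms and $\chi_2(\frac12A(y))=0$.

The maps $\chi_1$ and $\chi_2$ have the same orientation sign. Since $W$ commutes with a reflection, we may assume that both preserve orientation. Each $U^{(i)}$ and $V^{(i)}$ is conjugate to $W$ by a rotation. By (II), each therefore agrees near $0$ with a map $h_1P_dh_2\in\mathcal P$, where $h_1,h_2$ are compactly supported diffeomorphisms. Composing these maps gives a map in $\mathcal P$ equal to $w$ near $0$.

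The same argument at a regular point of any $P_{d'}$ gives a map in $\mathcal P$ of degree $(d')^{n-1}$ that is the identity near $0$. Composing with it makes the degree as large as we wish. ∎

**Proposition 6.2.** *Let $F\in\mathcal W$ and let $B$ be a closed ball centred at $0$. For arbitrarily large $m$ there are a quasiregular map $F_1:\mathbb R^n\to\mathbb R^n$ and embeddings $\psi_1,\dots,\psi_m:B\to\mathbb R^n\setminus B$ with disjoint images, such that*
$$F_1^{-1}(y)=F^{-1}(y)\sqcup\{\psi_1(y),\dots,\psi_m(y)\}\qquad(y\in B).$$
*Moreover, $F_1(x)=\lambda P_d(x/\lambda)$ for large $|x|$, for some $\lambda>0$ and $d\ge2$.*

*Proof.* Write $F$ as a product of generators and delete the diffeomorphisms. This gives a map $w$ as in Lemma 6.1. It preserves norms and is positively homogeneous. For large $R$ we have $B\subset B(0,R)$, $F=w$ on a neighbourhood of $\{|x|\ge R\}$, and $F(B(0,R))\subset B(0,R)$.

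Take $g$ from Lemma 6.1, equal to $P_d$ near infinity. It is proper and discrete, so it has finitely many zeros. Choose $\eta\in C_c^\infty(\mathbb R^n\setminus\{0\})$ equal to $1$ on an open set $O$ that contains all the zeros other than $0$. Put
$$\tilde g=g-\eta a,$$
where $a$ is a small vector outside the image of the exceptional null set of $g$. Such vectors exist because that image is null.

For small $a$, the map $\tilde g$ is quasiregular, by the local Lipschitz and Jacobian bounds on $g$. It has no zero on the compact set $\operatorname{supp}\eta\setminus O$. So each of its zeros other than $0$ is a solution of $g=a$ in $O$, and $\tilde g$ is a smooth local diffeomorphism near it. There are $m=d^{n-1}-\deg w$ such zeros, and this number can be made arbitrarily large.

For small $r$, we have $\tilde g=w$ on $B(0,2r)$. Also, $\tilde g^{-1}(\overline B(0,r))$ is the disjoint union of $\overline B(0,r)$ and $m$ sets, each mapped diffeomorphically onto $\overline B(0,r)$. Put $\lambda=R/r$ and define
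$$F_1(x)=\begin{cases}F(x),&|x|\le R,\\ \lambda\tilde g(x/\lambda),&|x|\ge R.\end{cases}$$
Both formulas equal $w$ near $|x|=R$. The $\psi_j$ are the $m$ additional inverse branches, restricted to $B$. ∎

## 7. The map and its dynamics

Fix $s\in(k,n)$ and a closed ball $B$ centred at $0$ with $K\subset\operatorname{int}B$. The objects $K$, $Q$, $c$ and $B$ do not depend on $N$. Choose a power $N$ of $2$ so large that Proposition 5.2 applies and
$$E_N^{-1}Q^{-1}(B)\subset\{|z|\le\tfrac12\},\qquad \vartheta:=(2N)^k(c/N)^s<1 .$$
Let $h$ and $\varphi_t$ be as in Proposition 5.2, and set $T=\beta h(\{|z|\le\frac12\})\subset\operatorname{int}K$.

The map $QE_N$ is realizable and $\beta h$ is standard. So there is $F\in\mathcal W$ with $F^{-1}(y)=\beta h(E_N^{-1}Q^{-1}(y))$ for all $y\in B$. By Propositions 4.2 and 5.2,
$$F^{-1}(B)\subset T,\qquad F^{-1}(y)=\{\varphi_t(y):t\in\Lambda\}\quad(y\in K). \tag{7.1}$$

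### The extra sheets

The set $\operatorname{int}K\setminus T$ is open and nonempty. So there is $c_1>0$ such that, for every $m$, it contains $m$ disjoint copies of $B$ scaled by $c_1m^{-1/n}$. Since $s<n$, we can apply Proposition 6.2 with $m$ so large that
$$r:=\Big(\frac{1-\vartheta}{m}\Big)^{1/s}\le c_1m^{-1/n}.$$
Choose orientation-preserving similarities $\varphi'_1,\dots,\varphi'_m$ of ratio $r$ such that the balls $\varphi_j'(B)$ are disjoint and lie in $\operatorname{int}K\setminus T$.

The set $T$ is a tubular neighbourhood of a submanifold of codimension two, so $\mathbb R^n\setminus T$ is connected. By (II), there is a diffeomorphism $H$, compactly supported in $\mathbb R^n\setminus T$, with $H\varphi_j'=\psi_j$ on $B$ for every $j$.

Put $F_2=F_1H$. Let $\mathcal S$ be the finite family consisting of all the $\varphi_t$ and all the $\varphi_j'$. By (7.1),
$$F_2^{-1}(B)\subset\operatorname{int}K,\qquad F_2^{-1}(y)=\{\varphi(y):\varphi\in\mathcal S\}\quad(y\in K). \tag{7.2}$$

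### Definition of $f$

Write $P(x)=\lambda P_d(x/\lambda)$. Choose $R_1\ge2\lambda$ so that $B\subset B(0,R_1)$ and $F_2=P$ on $\{|x|\ge R_1\}$. Choose a compactly supported radial diffeomorphism $\varrho$ such that:

* $\varrho$ is the identity on a ball containing $K$;
* $|\varrho(x)|\ge|x|$ everywhere;
* $|\varrho(x)|\ge R_1$ for $x\notin B$.

Define
$$f=\varrho F_2 .$$
This map is quasiregular and of polynomial type. Its degree is $(2N)^k+m$. By (7.2),
$$K_1:=f^{-1}(K)=\bigsqcup_{\varphi\in\mathcal S}\varphi(K)\subset\operatorname{int}K,\qquad f=\varphi^{-1}\text{ on }\varphi(K).$$
Hence $X=\bigcap_{j\ge0}f^{-j}(K)$ is the attractor of $\mathcal S$. It is a self-similar Cantor set contained in $\operatorname{int}K_1$. Since $\vartheta+mr^s=1$, the Moran–Hutchinson formula [Hu] gives $\dim_HX=s$.

### Uniform quasiregularity

If $x\notin\operatorname{int}K_1$, then $f(x)$ or $f^2(x)$ lies outside $K$. If $x\notin K$, then $|f(x)|\ge R_1$ by (7.2). If $|x|\ge R_1$, then $|f(x)|\ge2|x|$. Finally, $f=P$ on a forward invariant region $\{|x|>R_2\}$ with $R_2\ge R_1$.

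So every orbit consists of at most three consecutive parts:

1. steps in $\operatorname{int}K_1$, where $f$ is conformal;
2. a uniformly bounded number of intermediate steps;
3. steps in $\{|x|>R_2\}$, where the iterates $P^j(x)=\lambda P_{d^j}(x/\lambda)$ have uniformly bounded dilatation.

By the chain rule, $f$ is uqr.

### The Julia set

The iterates tend to $\infty$ locally uniformly off $X$. Points of $X$ have bounded orbits and are limits of points outside $X$. Thus $J(f)=X$.

The closed set $\mathbb R^n\setminus\operatorname{int}K_1$ is forward invariant and contains the branch set. So $f$ is hyperbolic.

The fixed points of finite compositions of maps in $\mathcal S$ are repelling periodic points, and they are dense in $X$. There are no periodic points in $\mathbb R^n\setminus X$.

This proves all of Theorem A except (1).

## 8. Wildness

We detect a nontrivial loop by its monodromy in the alternating group $G=A_5$. Every element of this group is a commutator.

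For $g\in G$, let $\xi_g$ be the principal $G$-bundle over $M\setminus\Sigma$ with trivial monodromy along $\mathbb T^k$ and monodromy $g$ around the $z$-circle.

Call a finite family $(\lambda_a)$ of embeddings $D\to M$ with disjoint images *good* if the following holds. For each $g\in G$ there is a principal $G$-bundle $\xi$ over $M\setminus\bigcup_a\lambda_a(\Sigma)$ such that:

* $\xi\cong\xi_g$ over $\{|z|\ge R\}$ for large $R$;
* for every $a$, we have $\lambda_a^*\xi\cong\xi_{g_a}$ over $D\setminus\Sigma$, for some $g_a\in G$.

If all the images lie in $\operatorname{int}D$, the first condition then holds with $R=1$.

Goodness is preserved by three operations.

**(a) Isotopy of the family.** This follows from (I).

**(b) Composition.** Suppose that $(\lambda_a)$ and $(\lambda'_{a'})$ are good and that the second family has images in $\operatorname{int}D$. Then $(\lambda_a\lambda'_{a'})$ is good. Indeed, over each $\lambda_a(D)$ replace $\xi$ by the bundle that the second family provides for $g_a$, and glue along $\lambda_a(\partial D)$.

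**(c) Lifting.** If every member of a good family lifts through $E_N$, then the family of all lifts is good. Indeed, pull back $\xi$, and note that $E_N^*\xi_g\cong\xi_g$.

**Lemma 8.1.** *The family $(\rho_a)$, $a\in\{0,1\}^k$, is good.*

*Proof.* First let $k=1$, and consider the pair $(\gamma,\iota\gamma)$. Write $g=g_0g_1g_0^{-1}g_1^{-1}$.

The annuli $\{v=u\}$ and $\{v=-u\}$ cut $Y$ into four sectors. The walls between the sectors are four half-annuli, which belong alternately to the two annuli. Take the trivial bundle over each sector. Across the parts of the walls inside $\Delta_0$ or $\Delta_1$, glue by the identity. Across the remaining parts, glue in cyclic order by $g_0,g_1,g_0^{-1},g_1^{-1}$.

Every point of the axis lies in the interior of $\Delta_0$ or of $\Delta_1$. So the monodromy around the axis at a point off $C_0\cup C_1$ is $g_1g_1^{-1}$, $g_0g_0^{-1}$ or $1$. In each case it is trivial. We therefore get a bundle over $Y\setminus(C_0\cup C_1)$.

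A large $z$-circle has monodromy $g$. A circle $\mathbb T\times\{z\}$ inside a sector has trivial monodromy. The untwisted longitude of $C_0$ is obtained by pushing $C_0$ slightly off $\{v=u\}$. It crosses the walls only inside $\Delta_1$, so its monodromy is trivial. The same argument applies to $C_1$. Thus $(\gamma,\iota\gamma)$ is good, and by (a) so is $(\rho_0,\rho_1)$.

For general $k$, pull these bundles back under the projection to $(x_i,z)$. This shows that each pair $(\rho_0^{(i)},\rho_1^{(i)})$ is good. Now apply (b). ∎

*Proof of Theorem A(1).* For $t\in\Lambda$ modulo $N\mathbb Z^k$, put
$$\lambda_t(y)=hp_N(\beta(y)+t),\qquad y\in D.$$
By (4.1), the maps $h^{-1}\lambda_t$ are exactly the lifts of the $\rho_a$ through $E_N$. By Lemma 8.1, (c) and (a), the family $(\lambda_t)$ is good. Its images lie in $\operatorname{int}D$, and $\varphi_t\beta=\beta\lambda_t$ on $D$. By (b), the family of all $j$-fold compositions of the $\lambda_t$ is good for every $j\ge1$.

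We claim that the map $\partial K\to S^1$, $\beta(x,z)\mapsto z$, extends continuously to $\mathbb R^n\setminus\operatorname{int}K$. By (I), it suffices to prove this with $e_0$ in place of $\beta$. We have $e_0=e'\times\mathrm{id}_{\mathbb R}$, where $e'$ embeds $\mathbb T^k\times\mathbb R$ in $\mathbb R^{n-1}$. By Jordan–Brouwer separation, the coordinate $u$ on $e'(\mathbb T^k\times[-1,1])$ extends to $\mathbb R^{n-1}$ with the values $\pm1$ on the two sides. Then $(u,v)/|(u,v)|$ is the required extension.

Fix $g\ne1$ and $j\ge1$. Take the bundle provided by the family of $j$-fold compositions, restrict it to $D$, and transport it to $K$ by $\beta$. By the claim, it extends over the exterior of $K$. We obtain in particular a bundle over the complement of
$$X_j=\bigcup_{t_1,\dots,t_j}\varphi_{t_1}\cdots\varphi_{t_j}(K)$$
with nontrivial monodromy along the loop $\mu=\beta(\{0\}\times S^1)$. So $\mu$ is not null-homotopic in $\mathbb R^n\setminus X_j$.

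The compact sets $X_j$ decrease, and their intersection lies in $X$. A null-homotopy of $\mu$ in $\mathbb R^n\setminus X$ would therefore miss some $X_j$, which is impossible. Thus $\mathbb R^n\setminus X$ is not simply connected.

A tame Cantor set in $\mathbb R^n$, $n\ge3$, has simply connected complement. Hence $X$ is wild. ∎

## 9. Proof of Theorem B

A set is *uniformly disconnected* if there is $\delta>0$ such that no two distinct points $a,a'$ of the set are joined by a finite chain in the set with steps at most $\delta|a-a'|$. This property passes, with a smaller constant, to Hausdorff limits of rescaled subsets.

We use the following known results.

**(F1)** A totally disconnected Julia set of a hyperbolic uqr map is uniformly disconnected [FV, Theorem 1.1].

**(F2)** A Cantor set in $\mathbb R^n$ is tame if and only if, for every $\varepsilon>0$, it is covered by the interiors of finitely many disjoint $n$-cells with bicollared boundaries and diameters less than $\varepsilon$ [Bi, Os]. Consequently, tameness passes to Cantor subsets, to finite disjoint unions, and to images under homeomorphisms between open sets.

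**(F3)** A Cantor set $C\subset\mathbb R^n$ of embedding dimension at most $n-3$ is tame. The hypothesis means that every compact polyhedron $\Pi$ of dimension at most two can be moved off $C$ by an arbitrarily small ambient isotopy supported arbitrarily near $\Pi\cap C$. See [Ed, Theorem 1.4 and its proof] and [DV, §3.4]; further references are collected in [Fr, §3].

**Lemma 9.1.** *Let $C\subset\mathbb R^n$ be a uniformly disconnected Cantor set. Then $\dim_HC<n$. If $\mathcal H^{k}(C)<\infty$, then $C$ is tame.*

*Proof.* There is an integer $L$ such that, whenever a cube is divided into $L^n$ equal subcubes, one of them misses $C$. Otherwise $C$ would contain a forbidden chain. Thus $\dim_HC\le\log(L^n-1)/\log L<n$.

Now suppose that $\mathcal H^k(C)<\infty$. If $C$ met a $k$-dimensional $C^1$ submanifold in positive measure, there would be forbidden chains near a density point, since $k\ge1$. So $C$ is purely $k$-unrectifiable. By the Besicovitch–Federer theorem [Mat, Theorem 18.1], its orthogonal projection to almost every $k$-plane is null.

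A compact polyhedron $\Pi$ of dimension at most two lies in finitely many affine $2$-planes. After almost any rotation, the projection of $C$ along each of these planes is null. Almost any subsequent translation then moves all the planes off $C$.

Thus arbitrarily small rigid motions move $\Pi$ off $C$. Cut off such a motion by a fixed bump function equal to $1$ near $\Pi\cap C$. If the motion is small enough, this gives the isotopy required in (F3). ∎

A self-similar Cantor set is uniformly disconnected and has finite Hausdorff measure in its dimension [Hu]. So Lemma 9.1 proves Theorem B for self-similar sets.

Now let $f$ be a hyperbolic uqr map whose Julia set $J$ is a wild Cantor set. The post-branch set is nonempty and forward invariant. After a Möbius conjugation it contains $\infty$, so $J\subset\mathbb R^n$. By (F1) and Lemma 9.1, $\dim_HJ<n$. It remains to prove that $\dim_HJ>k$.

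**Step 1: inverse branches at every scale.** Choose $r>0$ so that the balls $B(y,3r)$, $y\in J$, miss the post-branch set. For $x\in J$ and $j\ge0$, let
$$g_{x,j}:B(f^j(x),3r)\to\mathbb R^n$$
be the inverse branch of $f^j$ sending $f^j(x)$ to $x$. These maps are uniformly quasiconformal. Hence they are uniformly quasisymmetric on the balls $\overline B(f^j(x),r)$ [He, Theorem 11.14].

Let $d_j$ be the diameter of $\Omega_j=g_{x,j}(B(f^j(x),r))$. By quasisymmetry, $\Omega_j$ contains a ball about $x$ of radius comparable to $d_j$. If $\inf_j d_j>0$, the iterates would be uniformly bounded near $x$, and hence normal there. So $\inf_j d_j=0$.

Choose $r'\in(0,r)$ with $f(B(y,r'))\subset B(f(y),r)$ for all $y\in J$. Then $\Omega_{j+1}\supset g_{x,j}(B(f^j(x),r'))$. Hence $d_{j+1}\ge c_0d_j$, with $c_0>0$ independent of $x$ and $j$. Since $d_0=2r$, for every $x\in J$ and $0<t\le r$ there is $j$ with
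$$c_0t/2\le d_j\le t/2. \tag{9.1}$$

**Step 2: a packing estimate.** *There is $\varepsilon_0\in(0,\frac14)$ with the following property. For every $x\in J$ and $0<t\le r$, there is $\varepsilon\in[\varepsilon_0,\frac14]$ such that $J\cap\overline B(x,t/2)$ contains at least $2\varepsilon^{-k}$ points at mutual distances at least $4\varepsilon t$.*

Suppose not. For each $i\ge5$, let $(x_i,t_i)$ be a counterexample for $\varepsilon_0=1/i$. Pass to a subsequence along which the sets
$$t_i^{-1}\big((J\cap\overline B(x_i,t_i/2))-x_i\big)$$
converge in the Hausdorff metric to a compact set $Z$. This set is uniformly disconnected. For every $\varepsilon\le\frac14$, each $5\varepsilon$-separated subset of $Z$ has fewer than $2\varepsilon^{-k}$ points. Thus $\mathcal H^k(Z)<\infty$.

Choose $j_i$ for $(x_i,t_i)$ by (9.1), and put $y_i=f^{j_i}(x_i)$. The maps
$$\Theta_i(\zeta)=t_i^{-1}\big(g_{x_i,j_i}(y_i+\zeta)-x_i\big),\qquad|\zeta|<r,$$
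are uniformly quasisymmetric and fix $0$. Their images have diameters in $[c_0/2,1/2]$. Along a further subsequence, $y_i\to y\in J$ and $\Theta_i$ converges uniformly to a topological embedding $\Theta$ [He, Chapter 10]. Its image is open by invariance of domain.

Let $C$ be a relatively open and closed neighbourhood of $y$ in $J$, contained in $B(y,r/2)$. Complete invariance of $J$ gives $\Theta(C-y)\subset Z$. By Lemma 9.1, $\Theta(C-y)$ is tame. By (F2), $C$ is tame.

The backward orbit of every point of $J$ is dense in $J$ (see [Be]), so it meets $C$. The iterates of $f$ are local homeomorphisms at points of $J$, and $J$ is completely invariant. By (F2), every point of $J$ therefore has a tame open and closed neighbourhood in $J$. By compactness, $J$ is a finite disjoint union of tame Cantor sets, so it is tame. This contradiction proves the estimate.

**Step 3: mass distribution.** Put
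$$s'=k+\frac{\log2}{\log(1/\varepsilon_0)}>k .$$
Then $2\varepsilon^{-k}\ge\varepsilon^{-s'}$ for all $\varepsilon\in[\varepsilon_0,\frac14]$.

Start with a ball $\overline B(x,r)$, $x\in J$, of mass one. Repeatedly replace each ball of radius $t$ by the closed balls of radius $\varepsilon t$ centred at the points given by Step 2, and divide its mass equally among them. The new balls lie in the old one, and they are at least $2\varepsilon_0t$ apart. By induction, a ball of radius $t$ in this construction has mass at most $(t/r)^{s'}$. We obtain a non-atomic probability measure $\nu$ supported in $J$.

Let $E$ be a Borel set of positive measure. Take the smallest ball of the construction that contains $E\cap\operatorname{supp}\nu$, and let $t$ be its radius. Then $E$ meets two of its children, so $\operatorname{diam}E\ge2\varepsilon_0t$. Hence
$$\nu(E)\le\Big(\frac{\operatorname{diam}E}{2\varepsilon_0r}\Big)^{s'}.$$
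The mass distribution principle gives $\dim_HJ\ge s'>n-2$. ∎
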